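# The sharp Fourier decay of Frostman measures on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be an $s$-Frostman measure on a planar $C^2$ curve with nonzero curvature. We prove that
$$\int_{B_R}|\widehat\mu|^p\lesssim_\varepsilon R^{2-\min\{ps/2,\;3s,\;1+s\}+\varepsilon}$$
for all $0<s\le1$ and $p\ge2$. The exponent is sharp. The case $p=6$ proves a conjecture of Orponen. We deduce the estimate from a new refined Strichartz inequality.

## 1. Introduction

Throughout, $\Gamma$ is the graph of a function $\gamma\in C^2([-1,1])$ with $|\gamma'|\le A$ and $A^{-1}\le|\gamma''|\le A$. We write $B_R$ for any disc of radius $R\ge1$, and $e(y)=e^{2\pi iy}$. Implicit constants may depend on $A$.

### 1.1. Previous results

Let $\mu$ be a measure on $\Gamma$ with $\mu(B(y,r))\le r^s$ for all discs. The problem is to find the largest $\vartheta$ for which
$$\int_{B_R}|\widehat\mu|^6\lesssim_\varepsilon R^{2-\vartheta+\varepsilon}.\tag{1.1}$$
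Orponen [O] conjectured that the answer is $\min\{3s,1+s\}$. The following values were known; see the account in [OWY, §1.2].

| $\vartheta$ | Range | Authors |
|---|---|---|
| $2s+\beta(s)$, some $\beta(s)>0$ | $0<s<1$ | Orponen [O] (parabola); Dasu–Demeter [DD] ($C^3$ curves) |
| $9s/4$ | $s\le1/2$ | Demeter–Wang [DW] |
| $5s/2$ | $s\le2/3$ | Demeter–O'Regan (parabola); O'Regan–Wu–Yi [OWY] ($C^3$ curves) |
| $1+s$ (sharp) | $s\ge2/3$ | Orponen–Puliatti–Pyörälä [OPP] (parabola); Yi [Y] (general curves) |

Thus the conjecture was open for every $0<s<2/3$.

There are three related results. The conjectured power of $R$ is known when $6$ is replaced by a sufficiently large exponent [OPP, OPY]. Orponen and Shmerkin [OS] proved $\dim_H(S+S+S)=3s$ for Ahlfors $s$-regular subsets $S$ of the parabola with $s\le1/2$, and they record the case of Borel sets as a conjecture. Cushman, Demeter and Wu [CDW] proved the near-optimal bound for the exact three-fold additive energy of finite subsets of convex curves.

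### 1.2. New results

**Theorem 1.** *Let $0<s\le1$, $2\le p<\infty$, $\varepsilon>0$ and $R\ge1$. Let $\mu$ be a Borel measure on $\Gamma$ with $\mu(B(y,r))\le r^s$ for all $y\in\mathbb R^2$ and $r\ge1/R$. Then for all $g\in L^p(\mu)$,*
$$\int_{B_R}|\widehat{g\mu}|^p\le C(A,s,p,\varepsilon)\,R^{2-\min\{ps/2,\;3s,\;1+s\}+\varepsilon}\int|g|^p\,d\mu .$$
*In particular, (1.1) holds with $\vartheta=\min\{3s,1+s\}$.*

The exponent is sharp for every curve when $p\le6$ or $s\ge1/2$. For the parabola it is sharp in all cases.

**Corollary 2.** *Let $0<s\le1$.*

*(a) If $S_1,S_2,S_3\subset\Gamma$ are Borel sets of Hausdorff dimension at least $s$, then $\dim_H(S_1+S_2+S_3)\ge\min\{3s,1+s\}$.*

*(b) Let $0<\delta\le 1$, and let $S\subset\Gamma$ satisfy $\#(S\cap B(y,r))\le(r/\delta)^s$ for all $y$ and all $r\ge\delta$. Then the number of $(y_1,\dots,y_6)\in S^6$ with $|y_1+y_2+y_3-y_4-y_5-y_6|\le\delta$ is $\lesssim_\varepsilon\delta^{-\max\{2s,\,4s-1\}-\varepsilon}\,\#S$.*

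Theorem 1 follows from an inequality that has no Frostman hypothesis. For a finite complex measure $\nu$ on $[-1,1]$ and an interval $I\subset\mathbb R$, put
$$u(x,t)=E\nu(x,t)=\int e(x\xi+t\gamma(\xi))\,d\nu(\xi),\qquad u_I=E(1_I\nu).$$
With $I,J$ denoting intervals, define
$$\mathbf M=\sup_{t\in\mathbb R}\ \sup_{|J|=R}\int_J|u(x,t)|^2dx,\qquad 
\mathbf K(r)=\sup_{t\in\mathbb R}\ \sup_{\substack{|J|=r|I|\\ |I||J|\ge1}}\frac1{\sqrt{|I||J|}}\int_J|u_I(x,t)|^2dx .$$
So $\mathbf K(r)$ compares the mass in a phase-space rectangle with the square root of its area.

**Theorem 3.** *For all $\varepsilon>0$, $R\ge1$ and $\lambda>0$,*
$$\lambda^2\,\big|\{z\in B_R:|u(z)|>\lambda\}\big|\le C(A,\varepsilon)R^\varepsilon\,\mathbf M\sup_{1\le r\le R}\min\Big\{r,\frac{\mathbf K(r)^2}{\lambda^4}\Big\}.\tag{1.2}$$
*Consequently, $\int_{B_R}|u|^6\lesssim_\varepsilon R^\varepsilon\,\mathbf M\sup_{1\le r\le R}\mathbf K(r)^2$.*

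Since $u(\cdot,t)$ has spectrum in $[-1,1]$, we have
$$\|u\|_\infty^2\lesssim\sup_t\sup_{|J|=1}\int_J|u(x,t)|^2dx\lesssim\min\{\mathbf M,\mathbf K(1)\}.\tag{1.3}$$
The last assertion of Theorem 3 follows by summing (1.2) over dyadic $\lambda\ge\|u\|_\infty/R$ and using (1.3) for the smaller values.

### 1.3. Method

We expand $u$ in wave packets at all scales. Using the max-flow min-cut theorem, we transport the $L^2$ mass of a level set from short packets to long ones. This produces a random point together with a random line through it.

In the limit $R\to\infty$ we obtain two Lipschitz functions. The function $M(c)$ records the total mass of the packets of length $R^c$ that are used, and $K(c)$ records their phase-space concentration. We show that $M$ can decrease only where $K$ is at its running maximum, and that $M'+2K'\ge0$ almost everywhere on that set. This gives (1.2).

The only deep input is the two-ends Furstenberg inequality of Wang and Wu [WW], stated in Section 6. Several ideas come from earlier work:

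- Combining wave packets with Furstenberg estimates in this problem goes back to [DD].
- Turning a unitary matrix and a vector into a Markov kernel by max-flow is an idea of Aaronson [Aa]. We use different edge capacities.
- Multi-parameter Lipschitz functions describing point–line pairs appear in Cohen–Pohoata–Zakharov [CPZ].
- The quantity $\mathbf K(r)$ is modelled on the wave envelopes of Guth–Wang–Zhang [GWZ].

## 2. Consequences of Theorem 3

**Proof of Theorem 1.** Identify $\mu$ with its projection to $[-1,1]$. Then $\mu(I)\lesssim\min\{1,|I|^s\}$ for $|I|\ge1/R$. Let $u=E(g\mu)$, which is the reflection of $\widehat{g\mu}$.

Majorize $1_J$ by a function with integral $O(|J|)$ and spectrum in $[-1/|J|,1/|J|]$. Expanding the square and using $2|g(\xi)g(\xi')|\le|g(\xi)|^2+|g(\xi')|^2$, we get
$$\int_J|u_I(x,t)|^2dx\lesssim|J|\int_I|g|^2d\mu\cdot\sup_\xi\mu\big([\xi-|J|^{-1},\xi+|J|^{-1}]\big).\tag{2.1}$$
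Hence $\mathbf M\lesssim R^{1-s}\|g\|_{L^2(\mu)}^2$. This proves the case $p=2$.

Now suppose that $|g|\le1_S$ for some set $S$. Let $|J|=r|I|$ and $|I||J|\ge1$, with $1\le r\le R$. The right side of (2.1) is then $\lesssim|J|r^{-s}$. For $|I|\le1$ this follows from the Frostman bound at the scales $|I|$ and $1/|J|$. For $|I|>1$ it follows from $1/|J|\le1/r$. Therefore
$$\mathbf K(r)\lesssim r^{1/2-s},\qquad \mathbf M\lesssim R^{1-s}\mu(S).$$

If $s\le1/2$, the supremum in (1.2) is $\lesssim R^{1-2s}\lambda^{-4}$. If $s\ge1/2$, we use
$$\min\{r,r^{1-2s}\lambda^{-4}\}\le r^{1-\frac1{2s}}\big(r^{1-2s}\lambda^{-4}\big)^{\frac1{2s}}=\lambda^{-2/s}.$$
Put $p_s=\min\{6,2+2/s\}$, so that $sp_s/2=\min\{3s,1+s\}$. In both cases,
$$\lambda^{p_s}\big|\{z\in B_R:|u(z)|>\lambda\}\big|\lesssim_\varepsilon R^{2-sp_s/2+\varepsilon}\mu(S).$$
We sum this over dyadic $R^{-1}\le\lambda\lesssim1$. The region $|u|\le1/R$ contributes $O(\mu(S))$ to $\int_{B_R}|u|^{p_s}$, by the case $p=2$ and $p_s\ge4$. Thus
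$$\int_{B_R}|u|^{p_s}\lesssim_\varepsilon R^{2-sp_s/2+\varepsilon}\mu(S).$$

For general $g$ with $\|g\|_{L^{p_s}(\mu)}=1$, the part of $g$ where $|g|\notin[R^{-10},R^{10}]$ has $L^1(\mu)$ norm $O(R^{-10})$ and is negligible. The rest splits into $O(\log R)$ dyadic level sets. This proves the case $p=p_s$. The other cases follow by Riesz–Thorin interpolation with $p=2$ and with the trivial $L^\infty$ bound. ∎

**Sharpness.** Let $n=\lfloor R^s\rfloor$. Let $\mu$ be normalized Lebesgue measure on $\bigcup_{0\le i<n}[i/n,\,i/n+1/R]$, lifted to $\Gamma$. It is $s$-Frostman with constant $O(1)$. Centre $B_R$ at the origin.

For every finite positive measure $\pi$ on $\mathbb R^2$,
$$(\pi\times\pi)\{|y-y'|\le1/R\}\lesssim R^{-2}\int_{B_R}|\widehat\pi|^2.\tag{2.2}$$
To see this, integrate against a bump function with nonnegative Fourier transform. Hence $\int_{B_R}|\widehat\mu|^2\gtrsim R^{2-s}$, and Hölder's inequality gives $\int_{B_R}|\widehat\mu|^p\gtrsim R^{2-ps/2}$.

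For a small constant $c$, we have $|\widehat\mu(x,t)|\ge1/2$ whenever $|x|\le cR$, $\operatorname{dist}(x,n\mathbb Z)\le c$ and $|t|\le c$. This gives the lower bound $R^{1-s}$. For $\gamma(\xi)=\xi^2$ we may allow all $|t|\le cR$ with $\operatorname{dist}(t,n^2\mathbb Z)\le c$, which gives $R^{2-3s}$.

**Proof of Corollary 2.** (a) Let $0<s'<s$. Take nonzero compactly supported $s'$-Frostman measures $\mu_i$ on $S_i$, and let $\pi=\mu_1*\mu_2*\mu_3$. By Theorem 1 and Hölder's inequality, $\int|\widehat\pi(z)|^2|z|^{d-2}dz<\infty$ for $0<d<\min\{3s',1+s'\}$. So $\pi$ has finite $d$-energy, and its support has dimension at least $d$.

(b) Put $\mu=\delta^s\sum_{y\in S}\delta_y$ and $R=1/\delta$. Apply (2.2) to $\pi=\mu*\mu*\mu$, and then Theorem 1 with $p=6$. ∎

The rest of the paper proves (1.2).

## 3. Wave packets

Extend $\gamma$ to $[-2,2]$, keeping the bounds on $\gamma''$. Put $\sigma=1/(4A)$. Fix $\varphi\in C_c^\infty((-1,1))$ with $\sum_{n\in\mathbb Z}\varphi(\cdot-n)=1$. Fix $\psi$ with $\widehat\psi\in C_c^\infty((-2A,2A))$ and $\widehat\psi=\sigma$ on $[-A,A]$.

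For $w\ge1$ and $\eta\in w^{-1}\mathbb Z$, let $\Pi_{w,\eta}$ be the Fourier multiplier in $x$ with symbol $\varphi(w(\xi-\eta))$:
$$\Pi_{w,\eta}f(x)=\int f(x-wy)\,\check\varphi(y)\,e(w\eta y)\,dy.$$
As $\eta$ varies, these numbers are the Fourier coefficients of the periodization of $y\mapsto f(x-wy)\check\varphi(y)$. By Parseval and Cauchy–Schwarz,
$$\sum_\eta w|\Pi_{w,\eta}f(x)|^2\lesssim\int|f(y)|^2(1+|x-y|/w)^{-4}dy.$$
Summing in $x$, we get for every interval $J$ with $|J|\ge w$, and also for $J=\mathbb R$,
$$\sum_{x\in J\cap\sigma w\mathbb Z}\ \sum_{\eta\in w^{-1}\mathbb Z}w|\Pi_{w,\eta}f(x)|^2\lesssim\sup_{|J'|=|J|}\int_{J'}|f|^2.\tag{3.1}$$

A *packet of width $w$* is a triple
$$T=(\xi_T,x_T,t_T)\in(w^{-1}\mathbb Z\cap[-2,2])\times\sigma w\mathbb Z\times\sigma w^2\mathbb Z.$$
Write $z_T=(x_T,t_T)$ and define
$$\alpha_T=w^{1/2}\,\Pi_{w,\xi_T}u(z_T),$$
$$\Psi_T(z_T+(x,t))=w^{-1/2}e(x\xi_T+t\gamma(\xi_T))\,\psi\Big(\frac{x+t\gamma'(\xi_T)}w\Big)\psi\Big(\frac t{w^2}\Big).$$
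Then $|\alpha_T|\lesssim w^{1/2}\|u\|_\infty$. We claim that
$$u=\sum_{T\text{ of width }w}\alpha_T\Psi_T.\tag{3.2}$$

Let $e_\xi(x,t)=e(x\xi+t\gamma(\xi))$. It suffices to check that for $|\xi-\eta|\le1/w$,
$$\sum_{T:\,\xi_T=\eta}e_\xi(z_T-z)\,w^{1/2}\Psi_T(z)=1.$$
Write $z-z_T=(x,t)$, $y=(x+t\gamma'(\eta))/w$ and $\tau=t/w^2$. The summand equals $e(-y\zeta_1)\psi(y)\,e(-\tau\zeta_2)\psi(\tau)$, where
$$\zeta_1=w(\xi-\eta),\qquad\zeta_2=w^2\big(\gamma(\xi)-\gamma(\eta)-\gamma'(\eta)(\xi-\eta)\big)$$
both lie in $[-A,A]$. By Poisson summation, $\sum_{y\in y_0+\sigma\mathbb Z}e(-y\zeta)\psi(y)=1$ for all $y_0$ and $|\zeta|\le A$. Summing first in $x_T$ and then in $t_T$ proves (3.2).

For packets $T,T'$ of widths $w\le w'$, put
$$G_{TT'}=w^{1/2}\,\Pi_{w,\xi_T}\Psi_{T'}(z_T),\qquad 
\rho(T,T')=\frac{|x_T-x_{T'}+(t_T-t_{T'})\gamma'(\xi_{T'})|}{w'}+\frac{|t_T-t_{T'}|}{w'^2}.$$

**Lemma 4.** *The following hold, with constants independent of $w$ and $w'$.*

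*(a) $\alpha_T=\sum_{T'}G_{TT'}\alpha_{T'}$.*

*(b) $G_{TT'}=0$ unless $|\xi_T-\xi_{T'}|\le3A/w$. Also $|G_{TT'}|\lesssim_n(w/w')^{1/2}(1+\rho(T,T'))^{-n}$ for every $n$.*

*(c) For each $\tau$, the matrix formed by the rows of $G$ with $t_T=\tau$ has $\ell^2$ operator norm at most a constant $C_0$.*

*Proof.* Part (a) follows from (3.2).

For (b), note that $\Pi_{w,\xi_T}$ acts on $\Psi_{T'}$ by replacing the first factor $\psi$ with the function whose Fourier transform is $\widehat\psi(\zeta)\varphi(w(\xi_{T'}-\xi_T)+\zeta w/w')$. These functions form a bounded set in the Schwartz class. They vanish unless $|\xi_T-\xi_{T'}|\le3A/w$.

For (c), let $f=\sum_{T'}\beta_{T'}\Psi_{T'}(\cdot,\tau)$ be a finite sum. By (3.1), it suffices to show that $\|f\|_2\lesssim\|\beta\|_{\ell^2}$. The parts of $f$ with different $\xi_{T'}$ have boundedly overlapping spectra, so we may fix $\xi_{T'}$. Then $\sum_{T'}|\Psi_{T'}(x,\tau)|\lesssim w'^{-1/2}$ and $\int|\Psi_{T'}(x,\tau)|\,dx\lesssim w'^{1/2}$. Cauchy–Schwarz finishes the proof. ∎

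## 4. A Markov chain of wave packets

Suppose that (1.2) fails for some $A$ and some $\varepsilon_0>0$. Let $X$ be the level set in (1.2), and let $\Theta$ be the supremum there. Then there is a sequence of data $(\gamma,\nu,R,\lambda)$ along which
$$\frac{\lambda^2|X|}{R^{\varepsilon_0}\,\mathbf M\,\Theta}\to\infty.\tag{4.1}$$
All $o(1)$ terms refer to this sequence. We pass to subsequences freely.

By modulating and scaling $\nu$, we may assume that $B_R$ is centred at $0$ and that $\|u\|_\infty=1$. Then $\lambda<1$, and (1.3) gives $\mathbf M,\Theta\gtrsim1$. Since $|X|\lesssim R^2$, it follows that $R\to\infty$ and that eventually $\lambda\ge1/R$.

By Lemma 4(b), for any widths $1\le w\le w'\le R^{1/2}$ and any $L\ge2$,
$$\sum_{T':\,\rho(T,T')>L}|G_{TT'}\alpha_{T'}|\lesssim_n RL^{2-n}\qquad(n\ge3).\tag{4.2}$$
So we can choose $L=R^{o(1)}$ such that all these sums are at most $R^{-11}$. We also arrange that in (3.2) with $w=1$, the terms with $|z_T-z|>L$ contribute at most $R^{-11}$ to $u(z)$.

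Next choose a power of two $q\to\infty$ so slowly that $(L\log R)^{q^3}=R^{o(1)}$. In particular $R^{1/q}\ge2$. The *levels* are the numbers $j\in q^{-1}\mathbb Z\cap[0,1/2]$, and packets of level $j$ have width $R^j$. Every dyadic rational in $[0,1/2]$ is eventually a level.

Write $T\to T'$ if $T$ has some level $j$, $T'$ has level $j+1/q$, $|\xi_T-\xi_{T'}|\le3AR^{-j}$, and $\rho(T,T')\le L$. Suppose that a path of such arrows leads from $T$ of level $i$ to $T'$ of level $j$. Summing geometric series gives
$$\begin{gathered}|\xi_T-\xi_{T'}|\lesssim R^{-i},\qquad|t_T-t_{T'}|\lesssim LR^{2j},\\ |x_T-x_{T'}+(t_T-t_{T'})\gamma'(\xi_{T'})|\lesssim LR^j.\end{gathered}\tag{4.3}$$
For the last bound, note that in the step ending at level $i'$, replacing the slope by $\gamma'(\xi_{T'})$ costs $O(LR^{2i'}\cdot R^{-i'})$.

Let $\mathbb T_0$ be the set of level $0$ packets with $|z_T|\le2R$ and $|\alpha_T|\ge c_0\lambda$, where $c_0$ is a small constant. By (3.2), every point of $X$ is within distance $L$ of $z_T$ for some $T\in\mathbb T_0$. Hence
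$$|X|\lesssim L^2\,\#\mathbb T_0.\tag{4.4}$$
Let $\mathbb T_j$ be the set of level $j$ packets reachable from $\mathbb T_0$. They satisfy $|z_T|\lesssim LR$, so $\#\mathbb T_j\le R^3$. Call $T$ *heavy* if $|\alpha_T|\ge R^{-10}$.

**Lemma 5.** *Let $j<1/2$ be a level. There are numbers $P(T,T')\ge0$, for $T\in\mathbb T_j$ and $T'\in\mathbb T_{j+1/q}$, which vanish unless $T$ is heavy and $T\to T'$. They satisfy $\sum_{T'}P(T,T')=1$ for heavy $T$, and for all $\tau,T,T'$,*
$$\sum_{T:\,t_T=\tau}|\alpha_T|^2P(T,T')\lesssim|\alpha_{T'}|^2,\qquad|\alpha_T|\,P(T,T')\lesssim R^{-1/(2q)}|\alpha_{T'}|.$$

*Proof.* Fix $\tau$, and let $\mathcal A$ be the set of heavy $T\in\mathbb T_j$ with $t_T=\tau$. Form a network with the following edges:

- from the source to each $T\in\mathcal A$, with capacity $|\alpha_T|^2$;
- from $T$ to $T'$ whenever $T\to T'$, with capacity $2|\alpha_TG_{TT'}\alpha_{T'}|$;
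- from each $T'\in\mathbb T_{j+1/q}$ to the sink, with capacity $2C_0^2|\alpha_{T'}|^2$.

Write $\|\alpha\|_S^2=\sum_{T\in S}|\alpha_T|^2$. Consider a cut whose source side consists of the source, a set $S\subset\mathcal A$, and a set $S'\subset\mathbb T_{j+1/q}$. Its capacity is
$$\|\alpha\|^2_{\mathcal A\setminus S}+2\Sigma+2C_0^2\|\alpha\|_{S'}^2,\qquad\text{where }\ \Sigma=\sum_{T\in S,\ T'\notin S',\ T\to T'}|\alpha_TG_{TT'}\alpha_{T'}|.$$
By Lemma 4, the choice of $L$, and the bound $R^{-11}\le|\alpha_T|/4$ for $T\in S$,
$$\|\alpha\|_S^2=\sum_{T\in S}\sum_{T'}\overline{\alpha_T}\,G_{TT'}\alpha_{T'}\le C_0\|\alpha\|_S\|\alpha\|_{S'}+\Sigma+\tfrac14\|\alpha\|_S^2\le\tfrac12\|\alpha\|_S^2+C_0^2\|\alpha\|_{S'}^2+\Sigma .$$
So every cut has capacity at least $\|\alpha\|_{\mathcal A}^2$. By the max-flow min-cut theorem, some flow saturates all edges leaving the source. Let $|\alpha_T|^2P(T,T')$ be its value on the edge from $T$ to $T'$. The two estimates follow from the capacity constraints and Lemma 4(b). ∎

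For levels $i\le j$, let $P_{ij}$ be the product of these kernels from level $i$ to level $j$. Then
$$\sum_{T\in\mathbb T_i:\ t_T=\tau}|\alpha_T|^2P_{ij}(T,T')\le R^{o(1)}|\alpha_{T'}|^2,\tag{4.5}$$
$$|\alpha_T|\,P_{ij}(T,T')\le R^{-(j-i)/2+o(1)}|\alpha_{T'}|.\tag{4.6}$$

To prove (4.5), note from (4.3) that at each level, the packets reachable from time $\tau$ have only $O(L)$ different times. So each step loses a factor $O(L)$, and $(CL)^q=R^{o(1)}$.

To prove (4.6), note that the second estimate of Lemma 5 telescopes along each path from $T$ to $T'$. There are at most $(CL^2)^q=R^{o(1)}$ such paths. Indeed, $T'$ leaves $O(1)$ choices for the frequency at each level, and then there are $O(L^2)$ choices of position at each step.

Let $(T_j)$ be the Markov chain with these kernels, with $T_0$ uniform on $\mathbb T_0$. The chain stops if it reaches a packet that is not heavy. Denote its law by $\mathbb P$.

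Since $|\alpha_{T_0}|\gtrsim1/R$, (4.5) gives $\mathbb P(T_j=T')\le R^{2+o(1)}|\alpha_{T'}|^2$. So the chain meets a non-heavy packet with probability at most $qR^3R^{2+o(1)}R^{-20}=o(1)$. Otherwise we say that it *survives*.

## 5. Passing to exponents

### 5.1. A random point and line

For a surviving chain, set
$$(x,t)=z_{T_0},\qquad v=-\gamma'(\xi_{T_{1/2}}),\qquad\ell(\tau)=x+(\tau-t)v.$$
By (4.3),
$$|v+\gamma'(\xi_{T_j})|\lesssim R^{-j},\qquad|t-t_{T_j}|\lesssim LR^{2j},\qquad|\ell(t_{T_j})-x_{T_j}|\lesssim LR^j.\tag{5.1}$$

Write $\lfloor y\rfloor_r=r\lfloor y/r\rfloor$, and put $[t]_c=\lfloor t\rfloor_{R^c}$ and $[v]_a=\lfloor v\rfloor_{R^{-a}}$. Call a triple $(a,b,c)$ *admissible* if $a,b\ge0$ and $0\le c\le a+b\le1$. For admissible triples, define the random variables
$$Y_{a,b,c}=\big([t]_c,\ [v]_a,\ \lfloor\ell([t]_c)\rfloor_{R^b}\big),\qquad U_{a,b}=Y_{a,b,a+b}.$$
Thus $U_{a,b}$ specifies a tube of width $R^b$ and length $R^{a+b}$ through $(x,t)$ in the direction of $\ell$.

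We say that a variable $Z$ *determines* $Z'$ if each value of $Z$ is compatible with at most $R^{o(1)}$ values of $Z'$. We write $Z\simeq Z'$ if each determines the other.

A value of $Y_{a,b,c}$ fixes $t$ up to $R^c$, $v$ up to $R^{-a}$, and $\ell(\tau)$ up to $R^b+R^{-a}|\tau-[t]_c|$. This gives the following facts for admissible triples.

- **(Y1)** $Y_{a,b,c}$ determines $Y_{a',b',c'}$ if $a'\le a$, $b'\ge b$ and $c'\ge c$.
- **(Y2)** $(Y_{a,b,c},[t]_{c'})\simeq Y_{a,b,c'}$ if $c'\le c$, and $(Y_{a,b,c},[v]_{a'})\simeq Y_{a',b,c}$ if $a'\ge a$.
- **(Y3)** If two triples differ by at most $\eta$ in each coordinate, then each value of one variable $Y$ is compatible with $O(R^{4\eta})$ values of the other.

Since $\gamma'$ is bi-Lipschitz, (5.1) also gives the following for levels $i\le j$.

- **(Y4)** $T_j\simeq U_{j,j}$, $\ (T_j,t_{T_i})\simeq Y_{j,j,2i}$, and $(T_0,T_j)\simeq(T_0,T_i,T_j)\simeq Y_{j,0,0}$.

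### 5.2. Pigeonholing

Consider the $O(q^3)$ variables $T_j$, $(T_0,T_j)$, and $Y_{a,b,c}$ with $a,b,c\in q^{-1}\mathbb Z$. Give them a dummy value where they are undefined. Each such variable $Z$ takes at most $R^7$ values. So, outside an event of probability $o(1)$, the chain survives and all the numbers $p_Z(\omega)=\mathbb P(Z=Z(\omega))$ lie in $[R^{-8},1]$. On surviving chains, $R^{-10}\le|\alpha_{T_j}|\le R$.

We have $(C\log R)^{Cq^3}=R^{o(1)}$. Hence there is an event $\Omega$ of surviving chains, with $\mathbb P(\Omega)\ge R^{-o(1)}$, on which every $p_Z$ and every $|\alpha_{T_j}|$ is constant up to a factor $2$. Let $\mathbb P_\Omega=\mathbb P(\cdot\mid\Omega)$.

We say that a variable $Z$ has *exponent* $H(Z)$ if it takes at most $R^{H(Z)+o(1)}$ values on $\Omega$, each with $\mathbb P_\Omega$-probability at most $R^{-H(Z)+o(1)}$. This property is invariant under $\simeq$.

Pass to a diagonal subsequence along which the logarithms to base $R$ of the pigeonholed quantities converge, for all dyadic rational parameters. Each of the listed variables with dyadic rational parameters then has an exponent, and on $\Omega$,
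$$p_Z=R^{-H(Z)+o(1)},\qquad|\alpha_{T_j}|^2=R^{m_0(j)+o(1)}.\tag{5.2}$$
Here $m_0$ is a bounded function on the dyadic rationals in $[0,1/2]$.

By (Y3), every $Y_{a,b,c}$ has an exponent $F(a,b,c)$. The function $F$ is $4$-Lipschitz in the maximum norm, and the $o(1)$ terms are uniform over admissible triples. Put
$$N(a,b)=F(a,b,a+b)=H(U_{a,b}).$$

Write $H(Z\mid Z')=H(Z,Z')-H(Z')$. All such expressions used below exist by (Y2). A variable with exponent $H$ has Shannon entropy $(H+o(1))\log R$ under $\mathbb P_\Omega$. Since conditioning reduces entropy,
$$H(Z\mid Z'')\le H(Z\mid Z')\quad\text{if }Z''\text{ determines }Z'.\tag{5.3}$$

### 5.3. Two inequalities from the chain

**Lemma 6.** *There is a Lipschitz function $m$ on $[0,1/2]$, with $m(0)=m_0(0)$ and $m\le m_0$ at dyadic rationals, such that for $0\le i\le j\le1/2$,*
$$m(i)-m(j)\le F(j,j,2i)-N(i,i),\tag{5.4}$$
$$m(i)-m(j)\le2F(j,0,0)-2F(i,0,0)-(j-i).\tag{5.5}$$

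*Proof.* We first prove both inequalities for $m_0$ and dyadic rationals $i\le j$.

Let $(T',\tau)$ be a value of $(T_j,t_{T_i})$ on $\Omega$. By (5.2), every value $T$ of $T_i$ on $\Omega$ satisfies
$$\mathbb P(T_i=T)=R^{-N(i,i)-m_0(i)+o(1)}|\alpha_T|^2.$$
Multiply by $P_{ij}(T,T')$, sum over such $T$ with $t_T=\tau$, and use (4.5). This gives
$$\mathbb P_\Omega(T_j=T',\ t_{T_i}=\tau)\le R^{-N(i,i)-m_0(i)+m_0(j)+o(1)}.$$
By (Y4), there are at most $R^{F(j,j,2i)+o(1)}$ such values, and their probabilities sum to $1$. This proves (5.4) for $m_0$.

Next let $(S,T,T')$ be a value of $(T_0,T_i,T_j)$ on $\Omega$. By the Markov property, (5.2) and (4.6), its $\mathbb P$-probability is
$$\mathbb P(T_0=S,\ T_i=T)\,P_{ij}(T,T')\le R^{-F(i,0,0)-\frac{j-i}2+\frac{m_0(j)-m_0(i)}2+o(1)}.$$
There are at most $R^{F(j,0,0)+o(1)}$ such values. This proves (5.5) for $m_0$.

Now let $\phi(i,j)$ be the right side of either inequality. It vanishes for $i=j$ and is $9$-Lipschitz in $j$. On dyadic rationals, define
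$$m(j)=\inf_{0\le i'\le j}\{m_0(i')+9(j-i')\}.$$
Let $i\le j$. Clearly $m(j)\le m(i)+9(j-i)$. If $i'\le i$, then
$$m_0(i')+9(j-i')\ge m(i)+9(j-i)\ge m(i)-\phi(i,j).$$
If $i\le i'\le j$, then
$$m_0(i')+9(j-i')\ge m_0(i)-\phi(i,i')+9(j-i')\ge m(i)-\phi(i,j).$$
Thus $m(i)-m(j)\le\phi(i,j)\le9(j-i)$. So $m$ is Lipschitz, and its continuous extension has the stated properties. ∎

For $0\le c\le1$, and for $0\le a\le b$ with $a+b\le1$, define
$$M(c)=m(c/2)+N(c/2,c/2),\qquad k(a,b)=M(a+b)-N(a,b)-\frac{b-a}2,$$
$$K(c)=\max_{0\le a\le c/2}k(a,c-a).$$
These functions are Lipschitz. They satisfy $k(j,j)=m(j)\le K(2j)$ and $K(0)=m(0)$.

We will use Lemma 6 in the following two forms. First, if $a\le b$ and $0\le c'\le a+b\le1$, then
$$H([t]_{c'}\mid U_{a,b})\ge M(c')-M(a+b).\tag{5.6}$$
Indeed, put $j=(a+b)/2$. Since $U_{j,j}$ determines $U_{a,b}$, the left side is at least $F(j,j,c')-N(j,j)$. Now apply (5.4) with $i=c'/2$.

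Second, if $i\le j\le1/2$ and both $(i,b,c)$ and $(j,b,c)$ are admissible, then
$$2H([v]_j\mid Y_{i,b,c})\ge m(i)-m(j)+j-i.\tag{5.7}$$
This follows from (5.5), because $Y_{i,0,0}$ determines $Y_{i,b,c}$.

### 5.4. Reduction to an inequality between $M$ and $K$

**Lemma 7.**

*(a) $\lambda^2\le R^{K(0)+o(1)}$ and $\lambda^2|X|\le R^{M(0)+o(1)}$.*

*(b) $R^{M(1)}\le R^{o(1)}\mathbf M$.*

*(c) $R^{k(a,b)}\le R^{o(1)}\mathbf K(R^{a+b})$ for dyadic rationals $0\le a\le b$ with $a+b\le1$.*

*Proof.* (a) We have $|\alpha_{T_0}|\ge c_0\lambda$. Since $T_0$ is uniform, (5.2) gives $\#\mathbb T_0=R^{N(0,0)+o(1)}$. Now use (4.4).

(b) The packets of $\mathbb T_{1/2}$ have $O(L)$ different times and satisfy $|x_T|\lesssim LR$. By (3.1),
$$R^{M(1)-o(1)}\le\sum_{T\in\mathbb T_{1/2}}|\alpha_T|^2\lesssim L^2\mathbf M.$$

(c) Put $j=(a+b)/2$, $w=R^j$ and $r=w^2$. On $\Omega$, some value of $U_{a,b}$ occurs together with a family $\mathcal F$ of at least $R^{N(j,j)-N(a,b)-o(1)}$ values of $T_j$.

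By (5.1) and $a\le j$, the intervals $[\xi_T-1/w,\xi_T+1/w]$ with $T\in\mathcal F$ lie in a single interval $I$ with $R^{-a}\le|I|\lesssim R^{-a}$. So for these $T$, the coefficient $\alpha_T$ is unchanged when $u$ is replaced by $u_I$.

Again by (5.1), the packets of $\mathcal F$ have $O(L)$ different times. At each time, the points $x_T$ lie in $O(L)$ intervals $J$ of length $r|I|\ge w$. Here $1\le|I||J|\lesssim R^{b-a}$. So (3.1) gives
$$R^{M(a+b)-N(a,b)-o(1)}\le\sum_{T\in\mathcal F}|\alpha_T|^2\lesssim L^2R^{(b-a)/2}\,\mathbf K(r).\qquad∎$$

**Proposition 8.** *There is $c\in[0,1]$ such that*
$$M(0)-M(1)\le\min\{c,\ 2K(c)-2K(0)\}.$$

**Proof of (1.2), assuming Proposition 8.** By continuity, there are dyadic rationals $0\le a\le b$ with $a+b\le 1$ and
$$M(0)-M(1)\le\min\{a+b,\ 2k(a,b)-2K(0)\}+\varepsilon_0/2.$$
Lemma 7 then gives $\lambda^2|X|\le R^{\varepsilon_0/2+o(1)}\,\mathbf M\,\Theta$. This contradicts (4.1). ∎

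## 6. Incidence estimates

Identify the line $y=y_0+v\tau$ with the point $(y_0,v)\in[0,1]^2$. The following is [WW, Theorem 1.5] with their parameter $t$ equal to $1$. See also [OWY].

**Theorem (Wang–Wu).** *Let $0<\varepsilon_2<\varepsilon_1<1$, $\eta>0$ and $0<\delta<1$. Let $\mathcal L$ be a $\delta$-separated set of lines with $O(r/\delta)$ elements in each square of side $r\ge\delta$. For each $l\in\mathcal L$, let $W(l)\subset B(0,1)$ be a union of $\delta$-discs centred on $l$. Suppose that $|W(l)|\ge\Lambda\delta$, and that $|W(l)\cap B|\le\delta^{\varepsilon_2}|W(l)|$ for every disc $B$ of radius $\delta^{\varepsilon_1}$. Then*
$$\Big|\bigcup_{l\in\mathcal L}W(l)\Big|\gtrsim_{\eta,\varepsilon_1,\varepsilon_2}\delta^{\eta+\varepsilon_1/2}\Lambda^{1/2}\sum_{l\in\mathcal L}|W(l)|.$$

If instead each square of side $r\ge\delta$ contains at most $Qr/\delta$ of the lines, then
$$\delta^{-2}\Big|\bigcup_{l\in\mathcal L}W(l)\Big|\gtrsim Q^{-1}\delta^{\eta+\varepsilon_1/2}\Lambda^{3/2}\delta^{-1}\,\#\mathcal L.\tag{6.1}$$
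To see this, take nested grids of sides $2^i\delta$, $i\ge0$. Choose a maximal $\mathcal L'\subset\mathcal L$ with at most $2^i$ elements in each grid square of side $2^i\delta$. Every element of $\mathcal L$ lies in a grid square where equality holds. The maximal such squares are disjoint, so $\#\mathcal L\le Q\,\#\mathcal L'$. Now apply the theorem to $\mathcal L'$.

We return to the random variables of Section 5. Suppose that
$$a\ge0,\qquad d>0,\qquad a+d\le b,\qquad c:=a+b+d\le1.$$
Think of $\mathsf p=U_{a,b}$ as a point and of $\mathsf l=U_{a+d,b}$ as a line. Put
$$n=H([t]_{c-d}\mid\mathsf l),\qquad h=H([v]_{a+d}\mid\mathsf p),\qquad\kappa=K(c)-k(a+d,b).$$
Informally, there are $R^n$ points on each line and $R^h$ lines through each point. By (Y2),
$$H(\mathsf p)+h=F(a+d,b,a+b)=H(\mathsf l)+n.\tag{6.2}$$
Combining (6.2) with (5.6) and the definition of $k$, we get
$$n\ge M(c-d)-M(c),\qquad h\ge k(a,b)-k(a+d,b)+\frac d2.\tag{6.3}$$
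Also, since $k(a+d-y,b+y)\le K(c)$,
$$H(\mathsf l)-N(a+d-y,b+y)\le\kappa+y\qquad(0\le y\le d).\tag{6.4}$$

**Lemma 9.** *In this setting, suppose that $0<\varepsilon<d$ and $M(c-\varepsilon)>M(c)$. Then*

*(a) $2h\le d+\kappa+\varepsilon$;*

*(b) $2h+n\le d+2\kappa+\varepsilon$.*

*Proof.* All probabilities in this proof refer to $\mathbb P_\Omega$. Put $\beta=H([t]_{c-\varepsilon}\mid\mathsf l)$. Clearly $\beta\le\varepsilon$, and (5.6) gives $\beta>0$. Fix $0<\eta<\beta/5$.

*The configuration.* Let $\Omega_1$ be the event that the value of $\mathsf p$ has probability at least $R^{-H(\mathsf p)-\eta}$ and the value of $(\mathsf l,[t]_{c-d})$ has probability at least $R^{-H(\mathsf l)-n-\eta}$. By the definition of exponents, $\Omega_1$ has probability $1-o(1)$.

Call a value $l$ of $\mathsf l$ *good* if $\Omega_1\cap\{\mathsf l=l\}$ has probability at least $R^{-H(\mathsf l)-\eta}$. The good values carry probability $1-o(1)$, so there are at least $R^{H(\mathsf l)-o(1)}$ of them.

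For good $l$, let $\mathcal T(l)$ be the set of values of $[t]_{c-d}$ on $\Omega_1\cap\{\mathsf l=l\}$. Then
$$\#\mathcal T(l)\ge R^{n-\eta-o(1)},\qquad\#(\mathcal T(l)\cap J)\le R^{n-\beta+\eta+o(1)}\quad\text{if }|J|\lesssim R^{c-\varepsilon}.\tag{6.5}$$
The first bound holds because each value of $(\mathsf l,[t]_{c-d})$ has probability at most $R^{-H(\mathsf l)-n+o(1)}$. The second follows from the definition of $\Omega_1$, because the event $\{\mathsf l=l,\ [t]_{c-d}\in J\}$ has probability at most $R^{-H(\mathsf l)-\beta+o(1)}$.

Identify $l=(t_0,v_0,x_0)$ with the line $l(\tau)=x_0+v_0(\tau-t_0)$. For each $\tau\in\mathcal T(l)$, choose an outcome in $\Omega_1$ that realizes $(l,\tau)$, and let $p(l,\tau)$ be its value of $\mathsf p$. The three entries of $p(l,\tau)$ are
$$\tau,\qquad v_0+O(R^{-a}),\qquad l(\tau)+O(R^b),\tag{6.6}$$
and $|\tau-t_0|\le R^c$.

*Proof of (a).* We count triples $(l,\tau,\tau')$ with $l$ good, $\tau,\tau'\in\mathcal T(l)$ and $|\tau-\tau'|\ge R^{c-\varepsilon}$. By (6.5), there are at least $R^{H(\mathsf l)+2n-2\eta-o(1)}$ of them.

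For an upper bound, put $p=p(l,\tau)$ and $p'=p(l,\tau')$. There are at most $R^{H(\mathsf p)+o(1)}$ choices of $p$.

Fix $p$, and consider any outcome at which $\mathsf p$ equals a possible $p'$. By (6.6), its values of $t$, $v$ and $\ell(\tau)$ lie within $O(R^c)$, $O(R^{-a})$ and $O(R^{b+d})$ of the respective entries of $p$. So all these outcomes give only $O(1)$ values of $U_{a,b+d}$. Each $p'$ has probability at least $R^{-H(\mathsf p)-\eta}$. Hence there are at most $R^{H(\mathsf p)-N(a,b+d)+\eta+o(1)}$ choices of $p'$.

Given $p$ and $p'$, (6.6) fixes $v_0$ up to $O(R^{b-c+\varepsilon})=O(R^\varepsilon R^{-a-d})$. This leaves $O(R^\varepsilon)$ choices of $v_0$, and then $O(1)$ choices of $(t_0,x_0)$.

Comparing the two counts and letting $\eta\to0$ gives
$$H(\mathsf l)+2n\le2H(\mathsf p)-N(a,b+d)+\varepsilon.$$
Together with (6.2), and (6.4) for $y=d$, this proves (a).

*Proof of (b).* Group the good lines according to the values of $t_0$, $v_1=\lfloor v_0\rfloor_{R^{-a}}$ and $x_1=\lfloor x_0\rfloor_{R^{b+d}}$. To each group apply the affine map
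$$(y,\tau)\mapsto\tfrac1{10}\Big(R^{-b-d}\big(y-x_1-v_1(\tau-t_0)\big),\ R^{-c}(\tau-t_0)\Big).$$
Put $\delta=R^{-d}/100$. The images of the lines are $\delta$-separated and have parameters in $[0,1]^2$. For each $l$, the images of the points $(l(\tau),\tau)$ with $\tau\in\mathcal T(l)$ are $10\delta$-separated and lie in $B(0,1/2)$. Let $W(l)$ be the union of the $\delta$-discs centred at these images.

By (6.5) and $\eta<\beta/5$, the sets $W(l)$ satisfy the hypotheses of the Wang–Wu theorem with
$$\Lambda=R^{n-d-2\eta},\qquad\varepsilon_1=\varepsilon/d,\qquad\varepsilon_2=\beta/(2d).$$

Consider the lines of one group whose parameters lie in a square of side $R^y\delta$, where $0\le y\le d$. The corresponding outcomes give $O(1)$ values of $U_{a+d-y,b+y}$. Each good line has probability at least $R^{-H(\mathsf l)-\eta}$. So by (6.4) there are at most $R^{\kappa+y+\eta+o(1)}$ such lines, uniformly in $y$. Hence (6.1) applies with $Q=R^{\kappa+2\eta}$.

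By (6.6), each value of $\mathsf p$ occurs as $p(l,\tau)$ in $O(1)$ groups. In each of these groups, the discs associated with it lie in a single disc of radius $O(\delta)$. Summing (6.1) over the groups therefore gives
$$R^{H(\mathsf p)+o(1)}\ge R^{-\kappa-\frac\varepsilon2+\frac32(n-d)+d-O(\eta)}\,R^{H(\mathsf l)}.$$
Let $R\to\infty$ and then $\eta\to0$. By (6.2), the resulting inequality is (b). ∎

## 7. Proof of Proposition 8

Put
$$K^*(c)=\max_{0\le c'\le c}K(c'),\qquad\mathcal D=\{c\in(0,1):M'(c)\text{ exists and is negative}\}.$$
The function $K^*$ is Lipschitz and nondecreasing.

If $c\in\mathcal D$, then $M(c-\varepsilon)>M(c)$ for all small $\varepsilon>0$. So whenever $a+b+d\in\mathcal D$, the conclusions of Lemma 9 hold with $\varepsilon=0$.

**Step 1: $K(c)=K^*(c)$ for every $c\in\mathcal D$.**

Let $0\le a\le b$ with $a+b<c$. We claim that
$$2k(a,b)\le K(c)+K^*(c).\tag{7.1}$$

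Suppose first that $b\ge c/2$. Take $d=c-a-b$, so that $a+d\le b$. By (6.3) and Lemma 9(a),
$$2k(a,b)-2k(a+d,b)+d\le2h\le d+K(c)-k(a+d,b).$$
Hence $2k(a,b)\le K(c)+k(a+d,b)\le2K(c)$.

Suppose next that $b<j:=c/2$. Apply Lemma 9(a) with $(a,j,j-a)$ in place of $(a,b,d)$. This gives
$$2H([v]_j\mid U_{a,j})\le j-a+K(c)-m(j).$$
On the other hand, $U_{a,b}$ determines $U_{a,j}$. So by (5.3) and (Y2),
$$H([v]_j\mid U_{a,j})\ge H([v]_j\mid U_{a,b})=H([v]_b\mid U_{a,b})+H([v]_j\mid Y_{b,b,a+b}).$$
The first term on the right is at least $k(a,b)-m(b)+(b-a)/2$. This follows from (6.3) with $d=b-a$, and is trivial if $a=b$. By (5.7), the second term is at least $\frac12(m(b)-m(j)+j-b)$. Combining these bounds,
$$2k(a,b)\le K(c)+m(b)\le K(c)+K(2b).$$
Since $2b<c$, this proves (7.1).

Taking the supremum over $(a,b)$ in (7.1), and using continuity, gives $2K^*(c)\le K(c)+K^*(c)$. Thus $K^*(c)=K(c)$.

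**Step 2: $M'(c)+2K'(c)\ge0$ for almost every $c\in\mathcal D$.**

We may assume that $K$ is differentiable at $c$ and that $m$ is differentiable at $j=c/2$. There are two cases, according to where the maximum defining $K(c)$ is attained.

*Case 1: $K(c)=k(a,b)$ with $a+b=c$ and $a<b$.* Fix $0<\theta<1$. For small $d>0$ we have $a+d\le b$, $c+d\le1$, and
$$M(c+d-\theta d)-M(c+d)=-M'(c)\,\theta d+o(d)>0.$$
So Lemma 9(b) applies to $(a,b,d)$, with $c+d$ in place of $c$ and with $\varepsilon=\theta d$. Together with (6.3), it gives
$$2k(a,b)-2k(a+d,b)+d+M(c)-M(c+d)\le d+2K(c+d)-2k(a+d,b)+\theta d.$$
That is,
$$M(c)-M(c+d)\le2K(c+d)-2K(c)+\theta d.$$
Divide by $d$, let $d\to0$, and then let $\theta\to0$.

*Case 2: $K(c)=k(j,j)=m(j)$.* For small $d>0$, apply Lemma 9(b) with $(j-d,j,d)$ in place of $(a,b,d)$. Here $\kappa=0$, so $2h+n\le d$. By (5.7) and (6.3),
$$2h\ge m(j-d)-m(j)+d,\qquad n\ge M(c-d)-M(c).$$
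Hence
$$m(j-d)-m(j)+M(c-d)-M(c)\le0.$$
Dividing by $d$ and letting $d\to0$ gives $m'(j)+M'(c)\ge0$.

The function $c'\mapsto K(c')-m(c'/2)$ is nonnegative and vanishes at $c$, so its derivative at $c$ is zero. Thus $m'(j)=2K'(c)$, which completes Step 2.

**Step 3: conclusion.**

By Step 1, the nonnegative function $K^*-K$ vanishes on $\mathcal D$. So $(K^*)'=K'$ almost everywhere on $\mathcal D$, and Step 2 gives $(M+2K^*)'\ge0$ almost everywhere there. Almost everywhere outside $\mathcal D$, both $M'$ and $(K^*)'$ are nonnegative. Therefore the Lipschitz function $M+2K^*$ is nondecreasing on $[0,1]$.

Let $c=\sup(\mathcal D\cup\{0\})$. Then $M$ is nondecreasing on $[c,1]$. Also $K^*(c)=K(c)$, by Step 1 and continuity. Hence
$$M(0)-M(1)\le M(0)-M(c)\le2K(c)-2K(0).$$
Finally, (5.6) gives
$$M(0)-M(c)\le H([t]_0\mid U_{c/2,c/2})\le c,$$
because $[t]_c$ leaves only $O(R^c)$ choices for $[t]_0$. This proves Proposition 8, and with it Theorems 3 and 1. ∎
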